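\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{recol}[thm]{Recollection}
\newtheorem{rem}[thm]{Remark}

\newcommand{\map}{\operatorname{map}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\hocolim}{\operatorname{hocolim}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\DI}{\operatorname{DI}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\pcom}{{}^{\wedge}_p}
\renewcommand{\phi}{\varphi}

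\begin{document}
\title{A short proof of the classification of $p$-compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a new proof, at all primes, that connected $p$-compact groups and their spaces of self-equivalences are classified by root data over the $p$-adic integers. Like the earlier proofs, it starts from the known examples and the known description of the maximal torus normalizer. The main step, recovering the group from its normalizer, is done without reducing to simple groups and without case-by-case calculations. In particular, the obstruction groups are shown to vanish by an elementary argument, based on the quadratic action of the maximal torus on centers of subgroups.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we give a short proof of the classification of connected $p$-compact groups. The theorem is due to Andersen--Grodal--M{\o}ller--Viruel \cite{AGMV} for $p$ odd, and to Andersen--Grodal \cite{AG09} and, independently, M{\o}ller \cite{Mo07} for $p=2$. Those proofs reduce to simple groups, and then depend on calculations of obstruction groups made one type at a time. The proof given here needs neither step.

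We recall the terms in the statement. A \emph{$p$-compact group} $X$ is the loop space of a pointed, connected, $p$-complete space $BX$, with $H^*(X;\F_p)$ finite \cite{DW94}. Isomorphisms are homotopy equivalences of classifying spaces. A \emph{$\Z_p$-root datum} $\D=(W,L,\{\Z_pb_\sigma\})$ consists of a finitely generated free $\Z_p$-module $L$, a finite group $W\le\Aut(L)$ generated by reflections, and a rank one submodule $\Z_pb_\sigma\supseteq(1-\sigma)L$ for each reflection $\sigma\in W$, such that $w(\Z_pb_\sigma)=\Z_pb_{w\sigma w^{-1}}$. The \emph{coroot} $b_\sigma$ and the \emph{root} $\beta_\sigma$ are related by $\sigma(v)=v+\beta_\sigma(v)b_\sigma$. We also view roots as homomorphisms from the discrete torus $T=L\otimes\Z/p^\infty$ to $\Z/p^\infty$. Put
$$
Z=\bigcap_\sigma\ker(\beta_\sigma\colon T\to\Z/p^\infty),\qquad B^2\cZ(\D)=K(Z,2)\pcom,\qquad \Out(\D)=\Aut(\D)/W.
$$

A connected $p$-compact group $X$ has a root datum $\D_X$ and a maximal torus normalizer $j\colon BN\to BX$. We always take $N$ in its discrete form, as an extension of $W$ by $T$, and we write $i=j|_{BT}$. For $p=2$ the coroots are read off from certain \emph{root subgroups} $N_\sigma\le N$; see Recollection~\ref{r:root}. A self-equivalence $f$ of $BX$ satisfies $fi\simeq i\circ B\theta$ for some $\theta\in\Aut(\D_X)$, unique modulo $W$. This defines a homomorphism $\Phi$ from $\Out(BX)=\pi_0\Aut(BX)$ to $\Out(\D_X)$. We prove the classification in the form given in \cite[Thm.~1.2]{AG09}.

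\begin{thm}[Classification of $p$-compact groups]\label{main}
For every prime $p$, the rule $X\mapsto\D_X$ is a bijection from isomorphism classes of connected $p$-compact groups to isomorphism classes of $\Z_p$-root data. The homomorphism $\Phi\colon\Out(BX)\to\Out(\D_X)$ is an isomorphism, and there is an equivalence
$$
B\Aut(BX)\xrightarrow{\simeq}(B^2\cZ(\D_X))_{h\Out(\D_X)},
$$
the homotopy orbits being formed with the canonical action.
\end{thm}

Say that $X$ has \emph{primitive coroots} if no $b_\sigma$ lies in $pL$. In that case $\ker\beta_\sigma=T^\sigma$ for all $\sigma$, and $Z=T^W$. The condition always holds for $p$ odd, since $\beta_\sigma(b_\sigma)=\det\sigma-1$ is then a unit. For $p=2$ it holds in a finite cover. Most of the paper is spent on the following result.

\begin{thm}[Rigidity under the normalizer]\label{rigid}
Let $X$ and $X'$ be connected $p$-compact groups with primitive coroots, and let $j\colon BN\to BX$ and $j'\colon BN\to BX'$ be maximal torus normalizers. If $p=2$, assume that $j$ and $j'$ define the same root subgroups of $N$. Then the space of maps $BX\to BX'$ under $BN$ is contractible and consists of homotopy equivalences.
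\end{thm}

Here the space of maps under $BN$ is the homotopy fiber of $\map(BX,BX')\to\map(BN,BX')$ over $j'$.

\subsubsection*{Structure of the paper and outline of the proof}
Let $S\le N$ be the preimage of a Sylow $p$-subgroup of $W$. Conjugation in $X$ and in $X'$ defines two fusion systems $\cF$ and $\cF'$ on $S$.

\smallskip\noindent\emph{Prestep (Section~\ref{s:red}):} We deduce Theorem~\ref{main} from Theorem~\ref{rigid}. The latter is proved by induction on dimension, after two lemmas in Section~\ref{s:prelim}.

\smallskip\noindent\emph{Step 1 (Section~\ref{s:one}):} The induction hypothesis applies to the preimages in $X$ of the centralizers of elements of order $p$ in $X/Z$. It shows that a morphism of $\cF$ lies in $\cF'$ if it keeps a suitable element of order $p$ inside $T/Z$.

\smallskip\noindent\emph{Step 2 (Section~\ref{s:two}):} We conclude that $\cF=\cF'$. The only difficulty comes from rank two elementary abelian subgroups of $X/Z$ with finite centralizer. A direct argument with roots confines it to the case where $X/Z$ has rank $p-1$.

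\smallskip\noindent\emph{Step 3 (Section~\ref{s:three}):} We show that the obstructions to extending $j'|_{BS}$ uniquely over $BX$ vanish. The subgroups of $S$ that contain $T$ contribute a Mackey functor on $W$, which is acyclic. For any other subgroup $P$, the group $N_T(P)$ acts quadratically on the center of $P$, and we use this to show that $P$ contributes nothing.

\smallskip\noindent The appendix, Section~\ref{s:app}, states the published results that we use.

\subsubsection*{Related work}
We refer to \cite{AGMV} and \cite{Gr} for the history of the theorem. No result of \cite{AG09} or \cite{Mo07} is used here, and from \cite{AGMV} we take only the algebraic classification of $\Z_p$-reflection groups. The Prestep quotes work that is also an input to \cite{AG09}: the construction of the exotic groups, the description of $N$ and its automorphisms and the model for $B\Aut(BX)$ \cite{An,DW05,AG08}, and the description of the fundamental group \cite{DW09}. Some of that work uses the list of reflection groups, and we do not claim to simplify it. The proof of Theorem~\ref{rigid} does not use the list.

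Several ideas come from the earlier proofs. Induction on centralizers is M{\o}ller's method. The auxiliary central element and the use of $\SL(E)$ in Section~\ref{s:two} come from \cite[\S3]{AGMV}. From \cite{AG09} we take the passage to covers, the equivariant treatment of non-connected centralizers, and the appeal to the theorem of Dwyer--M{\o}ller \cite{DM}. Rigidifying over a subgroup decomposition follows \cite{VV} and \cite{AG09}. The norm criterion, Lemma~\ref{chain}, is Oliver's \cite{Ol06}. Quadratic action was used to kill higher limits by Oliver \cite{Ol04} and Glauberman--Lynd \cite{GL}, and for $p$ odd our Step~3 is an instance of their method.

The main new ingredients are Proposition~\ref{ranktwo} and the case $p=2$ of Proposition~\ref{norm}. They allow us to drop four parts of the proof in \cite{AG09}: the reduction to simple center-free groups, the inspection of the simple Lie types, the separate treatment of the exotic groups, and the type-by-type calculations of Jackowski--McClure--Oliver \cite{JMO}. We use the foundations of fusion systems laid in \cite{BLO}, but not the much harder uniqueness theorem for linking systems \cite{Ch,Ol13,GL,LL,Mol}. That theorem would give an equivalence $BX\simeq BX'$ after Step~2, but at $p=2$ it would not give the injectivity of $\Phi$, which the induction needs.

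\subsubsection*{Conventions}
For a $p$-compact group $G$ we write $G_1$ for the identity component and $\dim G$ for the mod $p$ cohomological dimension. We call $G$ \emph{finite} if $G_1$ is trivial, and \emph{infinite} otherwise. Homomorphisms into $G$ are \emph{conjugate} if the maps of classifying spaces are freely homotopic. For $P\le S$ we have $BC_X(P)=\map(BP,BX)_j$, where we write $j$ also for its restrictions. Abelian subgroups of $N$ are written additively when they are regarded as modules under conjugation.

\section{Reduction to Theorem~\ref{rigid}}\label{s:red}

\begin{proof}[Proof of Theorem~\ref{main}, assuming Theorem~\ref{rigid}]
We begin with existence. Let $\D$ be a root datum, and decompose $(W,L)$ as in Recollection~\ref{r:exist}. Each reflection lies in one factor, together with its coroot, so $\D$ decomposes too. On the factor $(W_1,L_1\otimes\Z_p)$, the module $\Z_pb_\sigma$ is $\ker(1+\sigma)$ or $2\ker(1+\sigma)$, and so is defined over $\Z$. This factor therefore comes from a compact connected Lie group $G$. Hence $\D$ is realized by the product of $G\pcom$ and some exotic groups.

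Next we prove two statements about connected $X$ and $X'$.
\begin{itemize}
\item[(a)] For each isomorphism $\theta\colon\D_X\to\D_{X'}$ there is an equivalence $f\colon BX\to BX'$ with $fi\simeq i'\circ B\theta$.
\item[(b)] A self-equivalence $f$ of $BX$ with $fi\simeq i$ is homotopic to the identity.
\end{itemize}
They give the bijection and show that $\Phi$ is an isomorphism. The map of Recollection~\ref{r:norm}(3) is then an isomorphism on all homotopy groups, which proves the last assertion.

Suppose first that the coroots are primitive. In (a), extend $\theta$ to an admissible isomorphism $N\to N'$ by Recollection~\ref{r:norm}(1), and apply Theorem~\ref{rigid}. In (b), parts (1) and (2) of the same recollection give $fj\simeq j$, so $f\simeq1$ by Theorem~\ref{rigid}.

In the remaining case $p=2$. Let $K=\ker(L\to\pi_1X)$ and $\tilde L=K+L^W$. By Recollection~\ref{r:norm}(1) and (4), isomorphisms of root data preserve $K$. We may therefore compute $K$ in the model $G^\wedge_2\times\DI(4)^s$, where it is the sum of the $2$-adic coroot lattice of $G$ and the lattices of the factors $\DI(4)$. So $\tilde L=K\oplus L^W$ has finite index in $L$. Every coroot is primitive in $\tilde L$, since a coroot of $G$ belongs to a basis of simple coroots, and $\DI(4)$ has primitive coroots. Let $q\colon B\tilde X\to BX$ be given by the finite cover with $\pi_1\tilde X=\tilde L/K$. Then $X=\tilde X/A$, where $A=\ker(\tilde T\to T)$, and by Lemma~\ref{roots}(2) the root datum of $\tilde X$ is $(W,\tilde L,\{\Z_2b_\sigma\})$. Hence (a) and (b) hold for these covers.

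In (a), $\theta$ restricts to an isomorphism $\D_{\tilde X}\to\D_{\tilde X'}$ that carries $A$ onto $A'$. By Recollection~\ref{r:quot}(2), the resulting equivalence and its inverse descend to the quotients, as does the homotopy on the torus. In (b), $f$ induces the identity on $\pi_2BX$, so it lifts to a self-equivalence $\tilde f$ of $B\tilde X$. Since $H^1(B\tilde T;A)=0$, the maps $\tilde f\tilde\imath$ and $\tilde\imath$, which lift the same homotopy class, are homotopic. Thus $\tilde f\simeq1$ and $fq\simeq q$, and $f\simeq1$ by Recollection~\ref{r:quot}(2).
\end{proof}

\section{Preliminaries on normalizers and non-connected groups}\label{s:prelim}

Both lemmas in this section are standard in substance; compare \cite{JMO} and \cite[\S4]{AG09}.

\begin{lemma}\label{overT}
Let $X$ be connected. For $T\le H\le N$, let $\mathcal M(H)$ be the space of maps $BH\to BX$ whose restriction to $BT$ is homotopic to $i$.
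\begin{enumerate}
\item $\pi_n(\mathcal M(H),j)\cong H^{2-n}(H/T;L)$ for $n\ge0$, naturally in $H$. In particular, a map in $\mathcal M(N)$ that is homotopic to $j$ on $BS$ is homotopic to $j$.
\item A monomorphism $\phi\colon H\to N$ with $j\circ B\phi\simeq j$ is conjugation by an element of $N$.
\item If $X$ has primitive coroots, then $\map(BX,BX)_1\to\map(BN,BX)_j$ is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $\mathcal M(H)$ is the space of homotopy fixed points of $H/T$ on $\map(BT,BX)_i\simeq K(L,2)$. This gives the formula in (1). The last statement of (1) follows because $H^2(W;L)\to H^2(S/T;L)$ is injective, by the transfer.

Since $C_H(T)=T$, composition with $j$ is an $H/T$-map
$$
K(T,1)\simeq\map(BT,BH)_{\mathrm{incl}}\longrightarrow\map(BT,BX)_i\simeq K(L,2),
$$
with fiber $K(L\otimes\Q,1)$. On homotopy fixed points it therefore induces a bijection $H^1(H/T;T)\to H^2(H/T;L)$ on components, and a $p$-completion $B(T^{H/T})\to\map(BH,BX)_j$ on the base component.

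In (2), $\phi|_T$ is an element of $W$, so after conjugating we may assume that it is the identity. As $W$ acts faithfully, $\phi$ is then also the identity modulo $T$. Its class in $H^1(H/T;T)$ vanishes by the bijection above, so $\phi$ is conjugation by an element of $T$.

In (3) we have $Z=T^W$, so both spaces are $p$-completions of $BZ$. The two maps from $BZ$ are compatible with restriction, because their adjoints $BN\to\map(BZ,BX)_j\simeq BX$ are both homotopic to $j$.
\end{proof}

\begin{lemma}\label{nonconn}
Let $G$ and $G'$ be $p$-compact groups with a common maximal torus normalizer $H$, such that $H\to\pi_0G$ and $H\to\pi_0G'$ have the same kernel $H_1$. Suppose that the space of maps $BG_1\to BG'_1$ under $BH_1$ is contractible and consists of equivalences. Then there is an equivalence $BG\to BG'$ under $BH$.
\end{lemma}

\begin{proof}
The spaces $BH$, $BG$ and $BG'$ fiber over $B(H/H_1)$ with fibers $BH_1$, $BG_1$ and $BG'_1$. A map $BG\to BG'$ under $BH$ and over $B(H/H_1)$ is a section of a fibration whose fiber is the space in the hypothesis. So such a map exists, and it is an equivalence on fibers.
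\end{proof}

\section{First part of the proof of Theorem~\ref{rigid}: Fusion in centralizers}\label{s:one}

Let $X$ and $X'$ be as in Theorem~\ref{rigid}, and assume the theorem in dimensions less than $\dim X$. If $W=1$, then $j$ and $j'$ are $p$-completions and there is nothing to prove. So assume $W\ne1$.

The groups $X$ and $X'$ have the same roots, and hence the same center $Z$. A bar will denote passage to the quotient by $Z$. The center-free groups $\bar X$ and $\bar X'$ share the normalizer $\bar N$, and they have the same roots by Lemma~\ref{roots}(2). Let $\cF$, $\cF'$ be the fusion systems of $X$, $X'$ on $S$, and let $\bar\cF$, $\bar\cF'$ be those of $\bar X$, $\bar X'$ on $\bar S$; see Recollection~\ref{r:fusion}.

\begin{lemma}\label{lift}
Let $Z\le P\le S$. Each $\phi\in\Hom_\cF(P,S)$ is the identity on $Z$ and induces a morphism $\bar\phi\in\Hom_{\bar\cF}(\bar P,\bar S)$. Every element of $\Hom_{\bar\cF}(\bar P,\bar S)$ arises in this way.
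\end{lemma}

\begin{proof}
The group $\phi(Z)$ maps trivially to $\bar X$, so it lies in $Z$. For $z\in Z$, the element $\phi(z)$ is then $W$-conjugate to $z$, and hence equal to $z$. The homotopy $j\circ B\phi\simeq j$ descends to the quotients by Recollection~\ref{r:quot}(2). Conversely, $BP\pcom$ and $BS\pcom$ are the homotopy pullbacks of $B\bar P\pcom$ and $B\bar S\pcom$ along $BX\to B\bar X$. A map $B\bar P\to B\bar S$ over $B\bar X$ thus lifts to a map $BP\pcom\to BS\pcom$ over $BX$, and the lift is induced by a homomorphism.
\end{proof}

Let $Z\le P\le S$, and let $x\in Z(\bar P)$ have order $p$. Call $\phi\in\Hom_\cF(P,S)$ \emph{adapted to $x$} if $\bar\phi(x)\in\bar T$. Call $\phi,\psi\in\Hom_\cF(P,S)$ \emph{equivalent} if $\psi\phi^{-1}\colon\phi(P)\to S$ lies in $\cF'$.

\begin{prop}\label{adapted}
Morphisms adapted to $x$ exist, and any two of them are equivalent. The same holds with $\cF$ and $\cF'$ interchanged.
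\end{prop}

\begin{proof}
The element $x$ is conjugate in $\bar X$ to some $x'\in\bar T$. Choose $x'$ in its $W$-orbit so that $C_{\bar S}(x')$ has index prime to $p$ in $C_{\bar N}(x')$. Then $\langle x'\rangle$ is fully centralized, so $x\mapsto x'$ extends to a morphism $\bar P\to\bar S$ in $\bar\cF$. Any lift to $\cF$ is adapted to $x$.

For the second claim we may assume that $x\in\bar T$, and we must show that a morphism $\phi$ adapted to $x$ satisfies $j'\circ B\phi\simeq j'$. The elements $x$ and $\bar\phi(x)$ are $W$-conjugate. After composing with conjugation by an element of $N$, we may therefore assume that $\bar\phi(x)=x$. Then $P$ and $\phi(P)$ lie in the preimage $H\le N$ of $C_{\bar N}(x)$. Form the homotopy pullbacks
$$
BG=BX\times_{B\bar X}BC_{\bar X}(x),\qquad BG'=BX'\times_{B\bar X'}BC_{\bar X'}(x).
$$
By Recollections~\ref{r:tori}(2) and \ref{r:quot}(1), $G$ and $G'$ are $p$-compact groups with maximal torus normalizer $H$, and their identity components have the same Weyl group. Also $\dim G<\dim X$, since $\bar X$ is center-free. By Lemma~\ref{roots}(1), the groups $G_1$ and $G'_1$ satisfy the hypotheses of Theorem~\ref{rigid}. Induction and Lemma~\ref{nonconn} now give an equivalence $BG\simeq BG'$ under $BH$.

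Choose a homotopy $j\circ B\phi\simeq j$. By Recollection~\ref{r:quot}(2) it covers a homotopy of maps $B\bar P\to B\bar X$. Precomposing the latter with the multiplication $B\langle x\rangle\times B\bar P\to B\bar P$ lifts it to $BC_{\bar X}(x)$. Together these homotopies show that $\phi$ and the inclusion $P\le H$ are conjugate in $G$. They are then conjugate in $G'$, and hence in $X'$. The equivalence $BG\simeq BG'$ serves equally well in the other direction.
\end{proof}

\section{Second part of the proof of Theorem~\ref{rigid}: The fusion systems agree}\label{s:two}

We keep the assumptions of Section~\ref{s:one} and prove the following.

\begin{thm}\label{fusion}
$\cF=\cF'$.
\end{thm}

We need two facts about finite centralizers. In both, $T$ and $S$ refer to the group $Y$.

\begin{lemma}\label{finite}
Let $Y$ be a connected $p$-compact group, and let $x\in T$ and $y\in C_S(x)$ have order $p$. Then $C_Y(x,y)$ is finite if and only if no root vanishes on $x$ and $T^y$ is finite.
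\end{lemma}

\begin{proof}
If a root vanishes on $x$, then $C_Y(x)_1$ is not a torus, and $C_Y(x,y)$ is infinite by Recollection~\ref{r:tori}(5). Otherwise $C_Y(x)_1$ is the maximal torus, and $C_Y(x,y)_1$ is the torus with fundamental group $L^y$.
\end{proof}

\begin{prop}\label{ranktwo}
Let $Y$ be a connected center-free $p$-compact group. Let $E=\langle x,y\rangle\le S$ be elementary abelian of rank two, and suppose that $C=C_Y(E)$ is finite.
\begin{enumerate}
\item If $Y$ has rank $p-1$, then $C=E$, and the fusion system of $Y$ contains $\SL(E)$.
\item Otherwise there is an element $a\in Z(C)$ of order $p$ for which $C_Y(x,a)$ and $C_Y(a,y)$ are both infinite.
\end{enumerate}
\end{prop}

The proposition is proved at the end of the section.

\begin{proof}[Proof of Theorem~\ref{fusion}]
Let $Z\le P\le S$, and let $x,y\in Z(\bar P)$ have order $p$. Write $x\sim y$ if the morphisms $P\to S$ adapted to $x$ are equivalent to those adapted to $y$. This is an equivalence relation, by Proposition~\ref{adapted}. Steps 1 and 2 show that it always holds.

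Put $E=\langle x,y\rangle$. By Lemma~\ref{lift} and the extension axiom, some $\cF$-morphism on $P$ carries $E$ to a fully centralized subgroup of $\bar S$. Restrictions of adapted morphisms are adapted. In proving $x\sim y$ we may therefore assume that $E$ is fully centralized and that $\bar P=C_{\bar S}(E)$, a Sylow subgroup of $C_{\bar X}(E)$.

\smallskip\noindent\emph{Step 1: $C_{\bar X}(E)$ is infinite.}
The maximal divisible subgroup of $\bar P$ is then non-trivial and normal, so it contains an element $a\in Z(\bar P)$ of order $p$. Every homomorphism $\bar P\to\bar S$ sends this subgroup into $\bar T$. Hence all $\cF$-morphisms on $P$ are adapted to $a$, and they are all equivalent.

\smallskip\noindent\emph{Step 2: $C_{\bar X}(E)$ is finite.}
Now $E$ has rank two and $\bar P=C_{\bar X}(E)$. If the rank of $\bar X$ is not $p-1$, then Proposition~\ref{ranktwo}(2) and Step 1 give $x\sim a\sim y$. So let the rank be $p-1$. Then $\bar P=E$, and after applying a morphism adapted to $x$ we may assume that $x\in\bar T$. By Lemma~\ref{finite}, $C_{\bar X'}(E)$ is finite too.

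Let $\Delta$ be the group of automorphisms of $P$ that are the identity on $Z$ and induce an element of $\SL(E)$. Put $\Gamma=\Delta\cap\Aut_\cF(P)$ and $\Gamma'=\Delta\cap\Aut_{\cF'}(P)$. Both groups map onto $\SL(E)$, by Proposition~\ref{ranktwo}(1) and Lemma~\ref{lift}. The inclusion is adapted to $x$, and some element of $\Gamma$ is adapted to $y$. It therefore suffices to prove $\Gamma=\Gamma'$.

Suppose that $p$ is odd. The kernel of $\Delta\to\SL(E)$ is the abelian $p$-group $K=\Hom(E,Z)$. By Proposition~\ref{adapted}, an element of $\Delta$ that preserves $\langle x\rangle$ lies in $\Gamma$ if and only if it lies in $\Gamma'$. So $\Gamma$ and $\Gamma'$ meet $K$ in the same subgroup $K_0$, which is normal in $\Delta=K\Gamma$. They also contain a common lift $\iota$ of $-1\in\SL(E)$. Since $\iota$ inverts $K$, its centralizer in $\Delta/K_0$ maps injectively to $\SL(E)$. This centralizer contains $\Gamma/K_0$ and $\Gamma'/K_0$, so it equals both.

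Suppose that $p=2$. Then $W=\langle\sigma\rangle$ and $T^+(\sigma)\le Z$, so $X=X(\sigma)$, $X'=X'(\sigma)$ and $N=ZN_\sigma$. The group $P_\sigma=P\cap N_\sigma$ is invariant under $\Gamma$ and under $\Gamma'$, by the definition of the common root subgroup $N_\sigma$. We have $P=ZP_\sigma$, and $Z\cap P_\sigma=T^\sigma\cap T^-(\sigma)$ has order two. Thus $P_\sigma$ has order eight. It is non-abelian, because $\sigma$ inverts the cyclic group $P_\sigma\cap T^-(\sigma)$ of order four. Every automorphism of $P_\sigma$ that is trivial on $E$ is therefore inner. So elements of $\Gamma$ and $\Gamma'$ with the same image in $\SL(E)$ differ by an inner automorphism of $P$, and $\Gamma=\Gamma'$.

\smallskip\noindent\emph{Step 3: Conclusion.}
Choose $u\in T$ whose image $x\in\bar T$ has order $p$ and is central in $\bar S$. Let $P$ be $\cF$-centric and $\cF$-radical. Then $Z\le P$, and $u$ normalizes $P$ and acts trivially on $\bar P$. The $\cF$-automorphisms of $P$ that are trivial on $\bar P$ form a torsion subgroup of $\Hom(\bar P,Z)$. Their image in $\Out_\cF(P)$ is thus a normal $p$-subgroup, and so is trivial. Hence $u\in P$, as $P$ is centric.

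Now the inclusion of $P$ is adapted to $x$, and any $\alpha\in\Aut_\cF(P)$ is adapted to $\bar\alpha^{-1}(x)$. Since $x\sim\bar\alpha^{-1}(x)$, we get $\alpha\in\cF'$. Alperin's fusion theorem gives $\cF\subseteq\cF'$, and the other inclusion follows by symmetry.
\end{proof}

The next observation is used both below and in Section~\ref{s:three}.

\begin{lemma}\label{parity}
Let $p=2$, and let $\Sigma\subseteq W$ be a set of reflections closed under conjugation by its own elements. Suppose that $x\in T$ has order two and $\beta_\sigma(x)\ne0$ for all $\sigma\in\Sigma$. Then $\beta_\sigma(\tau x-x)=0$ for all $\sigma,\tau\in\Sigma$.
\end{lemma}

\begin{proof}
Up to a unit, $\beta_\sigma\circ\tau$ is the root of $\tau^{-1}\sigma\tau$. So $\beta_\sigma(\tau x)$ and $\beta_\sigma(x)$ both equal the element of order two in $\Z/2^\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ranktwo}]
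We may take $E$ fully centralized, so that $C=C_S(E)$. As in the first paragraph of the proof of Proposition~\ref{adapted}, the fusion system of $Y$ contains morphisms $\phi_x,\phi_y\colon C\to S$ with $\phi_x(x)\in T$ and $\phi_y(y)\in T$. Comparing orders gives $\phi_x(C)=C_S(\phi_xE)$, and likewise for $y$. Consider the normal subgroups $A_x=\phi_x^{-1}(T)$ and $A_y=\phi_y^{-1}(T)$ of $C$.

Let $C$ act on $T$ and $L$ through $\phi_x$. The kernel of the action is $A_x$, and $A_x\cong T^y$. This group is finite, so $y$ has no non-zero fixed vector in $L$. Thus $L$ is a free $\Z_p[\zeta]$-module, where the primitive $p$th root of unity $\zeta$ acts as $y$. If its rank is $k$, then $Y$ has rank $k(p-1)$, and $A_x\cong L/(1-\zeta)L\cong(\Z/p)^k$. By symmetry $A_y\cong(\Z/p)^k$. The action of $C$ on $L$ is $\Z_p[\zeta]$-linear.

If $k=1$, then $C/A_x$ is a $p$-subgroup of $\Z_p[\zeta]^\times$, so it has order at most $p$, and $C=E$. Since $1-y$ is surjective on $T$, some element of $T$ induces the transvection $x\mapsto x$, $y\mapsto xy$. By symmetry the opposite transvection is induced too. These generate $\SL(E)$, which proves (1).

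Let $k\ge2$. If $A_x\cap A_y\ne1$, any element of order $p$ in $A_x\cap A_y\cap Z(C)$ will serve as $a$. Otherwise $A_y$ acts faithfully on $L\otimes\Q\cong\Q_p(\zeta)^k$. After diagonalizing, it is the group of all diagonal matrices of order dividing $p$. Let $y_m\in A_y$ have entry $\zeta$ in place $m$ and $1$ elsewhere. Conjugation by $C$ preserves eigenvalues, so it permutes the basis $y_1,\dots,y_k$ of $A_y$. The group $C_Y(x,y_1)$ is infinite because $y_1$ has non-zero fixed vectors, and $C_Y(y_1,y)$ is infinite because $\phi_y(A_y)\le T$. It remains to show that $y_1$ is central in $C$.

An element $v=\sum c_my_m$ with all $c_m\in\F_p^\times$ has no non-zero fixed vector, so $C_Y(x,v)$ is finite by Lemma~\ref{finite}. From now on identify $C$ with $\phi_y(C)$, so that $A_y\le T$. Lemma~\ref{finite}, applied to the pair $(v,x)$, gives
$$
\sum_m c_m\beta_\sigma(y_m)\ne0\qquad\text{for all reflections $\sigma$ and all }c_1,\dots,c_k\in\F_p^\times.
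$$

If $p=2$, then by Lemma~\ref{parity} the element $\tau v-v=b_\tau\otimes\frac12$ lies in the center of $Y$ for every reflection $\tau$. It is therefore zero. So $W$ fixes every element of order two in $T$, and $y_1$ is central in $C$.

If $p$ is odd, the displayed condition forces each root to be non-zero on exactly one $y_m$, since with two or more non-zero terms the $c_m$ could be chosen to make the sum vanish. So the sets $\Sigma_m$ of reflections that move $y_m$ partition the reflections of $W$. None of them is empty, as $Y$ is center-free. Let $\sigma\in\Sigma_1$, and let $\tau$ be any reflection. If $\tau\notin\Sigma_1$, then $\tau$ fixes $y_1$, so $\tau\sigma\tau^{-1}$ moves $y_1$. If $\tau\in\Sigma_1$, then $\tau\sigma\tau^{-1}$ fixes $y_2,\dots,y_k$. In both cases $\tau\sigma\tau^{-1}\in\Sigma_1$, so $\Sigma_1$ is $W$-invariant. An element of $C$ taking $y_1$ to $y_m$ conjugates $\Sigma_1$ to $\Sigma_m$. Hence $m=1$, and $y_1$ is central.
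\end{proof}

\section{Third and final part of the proof of Theorem~\ref{rigid}: Vanishing of the obstructions}\label{s:three}

Let $\bO$ be the orbit category of $\cF$ described in Recollection~\ref{r:decomp}, and put $\Pi_n(P)=\pi_n(\map(BP,BX)_j)$. The following theorem does not depend on the induction.

\begin{thm}\label{vanish}
If $X$ is connected with primitive coroots, then $\lim^m_\bO\Pi_n=0$ for all $m,n\ge1$.
\end{thm}

For a finite group $Q$, let $\nu_Q=\sum_{g\in Q}g$ be the norm element. We first recall Oliver's criterion \cite{Ol06} for the groups $\Lambda^*$ of Recollection~\ref{r:lim}, with its proof.

\begin{lemma}\label{chain}
Let $\Gamma$ be a finite group and $V$ an $\F_p[\Gamma]$-module with $\Lambda^k(\Gamma;V)\ne0$. Then there are $p$-subgroups $1=Q_0<\dots<Q_k$ such that $Q_k$ is a Sylow $p$-subgroup of $\bigcap_{m=0}^kN_\Gamma(Q_m)$, and $\nu_{Q_k}V\ne0$.
\end{lemma}

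\begin{proof}
If $k=0$, then $V\ne0$ and $p\nmid|\Gamma|$, as required. Let $k\ge1$. The functor $Q\mapsto\nu_QV\subseteq V^Q$ is a Mackey functor, so it has no higher limits. It contains the functor that defines $\Lambda^*(\Gamma;V)$, so the quotient has non-zero $\lim^{k-1}$. Filtering the quotient by conjugacy classes gives a $p$-subgroup $Q_1\ne1$ with $\Lambda^{k-1}(N_\Gamma(Q_1)/Q_1;\nu_{Q_1}V)\ne0$. Now use induction on $k$.
\end{proof}

\begin{prop}\label{norm}
Let $X$ be connected with primitive coroots. Let $P=P_0<\dots<P_k=R$ be subgroups of $S$, each normal and of finite index in $R$, with $T\not\le P$. Assume that
\begin{itemize}
\item[$(*)$] for each $\phi\in\Hom_\cF(R,S)$, every element of $T$ that normalizes all the groups $\phi(P_m)$ lies in $\phi(R)$.
\end{itemize}
Then $\nu_{R/P}$ annihilates $D=\{d\in Z(P)\mid d^p=1\}$.
\end{prop}

\begin{proof}
Suppose that $x=\nu_{R/P}\,d\ne0$ for some $d\in D$. Put
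$$
M=T/(T\cap P),\qquad A=(T\cap R)/(T\cap P).
$$
The group $M$ is non-zero and divisible, and $A$ is a subgroup both of $M$ and of $R/P$. The group $R$ acts on $T$ through a finite $p$-group. We shall use repeatedly that such an action on a non-zero abelian $p$-torsion group has non-zero fixed points.

\smallskip\noindent\emph{Step 1: $A$ has order two.}
If $u\in T$ represents an element of $M^R$, then $[u,R]\le P$. So $u$ normalizes each $P_m$, and $u\in R$ by $(*)$. Thus $A\ne0$.

For $u\in T\cap R$ and $e\in D$, the commutator $(u-1)e=[u,e]=(1-e)u$ lies in $D\cap T$, which $T$ centralizes. Hence the square of the augmentation ideal of $\F_p[A]$ annihilates $D$. If $|A|>2$, this square contains $\nu_A$. Indeed, $\nu_A=(u-1)^{p-1}$ if $A=\langle u\rangle$ has order $p$. If $A$ is larger, $\nu_A$ is the product of the norm of a subgroup of order $p$ and a sum of coset representatives, and both factors have augmentation zero. Since $\nu_{R/P}$ is a left multiple of $\nu_A$, we conclude that $|A|=2$. This finishes the proof for $p$ odd. From now on $p=2$.

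\smallskip\noindent\emph{Step 2: Fixed points on $M$.}
Let $t\in T\cap R$ represent the generator of $A$. Let $l\ge1$ be minimal with $t\in P_l$, and put $Q=P_{l-1}$. We claim that $M^Q=A$. Clearly $A\le M^Q$. If the inclusion is proper, choose $u\in T$ representing a non-zero $R$-fixed element of $M^Q/A$. Then $[u,Q]\le P$ and $[u,R]\le T\cap R\le P_l$. So $u$ normalizes every $P_m$, and $(*)$ gives $u\in R$, a contradiction.

\smallskip\noindent\emph{Step 3: A four-group.}
Put $z=\nu_{Q/P}\,d\in D\cap Z(Q)$. Then
$$
x=\sum_{g\in R/Q\langle t\rangle}g(1+t)z,
$$
so $(1-z)t=(1+t)z\ne0$. As $z$ centralizes $T\cap P$, the endomorphism $1-z$ of $T$ induces a $Q$-map $M\to T$. This map is injective on $M^Q=A$, and so it is injective. It is thus a $Q$-isomorphism from $M$ onto $T^-=(1-z)T$. In particular $z$ acts as $-1$ on $M$.

For $g\in R$, the element $gzg^{-1}$ also acts as $1$ on $T\cap P$ and as $-1$ on $M$. So $[g,z]$ acts on $T$ as $1+\epsilon$, with $\epsilon$ in the torsion-free group $\Hom(M,T\cap P)$. Since $[g,z]$ has finite order, $\epsilon=0$. Hence $1-z\colon M\to T$ is an $R$-map, and $(1-z)t$ is fixed by $R$. The displayed formula becomes $x=|R:Q\langle t\rangle|\,(1-z)t$, and the index must be $1$. We have shown that
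$$
Q=P_{k-1},\qquad R=Q\langle t\rangle,\qquad x=(1-z)t,\qquad (T^-)^Q=\langle x\rangle .
$$
It follows that $U=\langle x,z\rangle$ is a normal four-subgroup of $R$.

Some $\cF$-morphism on $R$ carries $U$ to a fully centralized subgroup. Transport the chain and $d$ along it. The hypotheses are preserved, so everything proved so far holds again, with a new $t$. The elements $x=\nu_{R/P}\,d$ and $z=\nu_{P_{k-1}/P}\,d$ depend only on the chain and on $d$. We may therefore assume that $U$ is fully centralized. Then the maximal divisible subgroup $T^+$ of $T^z=C_T(U)$ is a maximal torus of $C_X(U)$.

\smallskip\noindent\emph{Step 4: A contradiction.}
Let $W^+\le W$ be the pointwise stabilizer of $T^+$. It contains the non-trivial image of $z$, and it is the Weyl group of the connected group $C_X(T^+)$. So its set of reflections $\Sigma$ is non-empty. The fixed space of $W^+$ in $L\otimes\Q$ equals that of $z$. Its $W^+$-invariant complement is then the $(-1)$-eigenspace of $z$, so $W^+$ preserves $T^-$.

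We claim that $\beta_\sigma(x)\ne0$ for all $\sigma\in\Sigma$. Otherwise the identity component of $G=C_X(\langle T^+,x\rangle)$ is not a torus, and neither is that of $G/T^+$. By Recollections~\ref{r:tori}(5) and \ref{r:quot}(3), we then have $\dim C_G(z)>\dim T^+$. But $C_G(z)$ is the centralizer of the maximal torus $T^+$ in $C_X(U)$, so its identity component is that torus. This proves the claim.

Let $B\le T^-$ be generated by the elements $\tau x-x$ with $\tau\in\Sigma$. These are non-zero, because $\beta_\tau(x)\ne0$ and the coroots are primitive. The group $Q$ fixes $x$ and permutes $\Sigma$, so it preserves $B$. Hence $B$ contains $(T^-)^Q=\langle x\rangle$. By Lemma~\ref{parity}, each $\beta_\sigma$ with $\sigma\in\Sigma$ vanishes on $B$. This contradicts the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vanish}]
Let $P$ be an object of $\bO$ with $T\not\le P$, which we may take fully normalized. Put $\Gamma=\Out_\cF(P)$, and let $D$ be as in Proposition~\ref{norm}. Suppose that $\Lambda^k(\Gamma;V)\ne0$ for some subquotient $V$ of $D$. Conjugate the chain given by Lemma~\ref{chain} into the Sylow subgroup $N_S(P)/P$ of $\Gamma$, and write $Q_m=P_m/P$ and $R=P_k$.

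Condition $(*)$ holds for this chain. Indeed, if $u\in T$ normalizes all the $\phi(P_m)$, then $\phi^{-1}c_u\phi$ defines a $p$-element of $\bigcap_mN_\Gamma(Q_m)$. It lies in the normal Sylow subgroup $Q_k$, so $u\in\phi(R)\,C_S(\phi P)=\phi(R)$. Proposition~\ref{norm} now gives $\nu_{Q_k}V=0$, a contradiction. Thus $\Lambda^*(\Gamma;V)=0$ for all subquotients $V$ of $D$.

We have $\Pi_n(P)=\pi_n(BZ(P)\pcom)$, which is zero for $n>2$. The module $\Pi_1(P)$ is a finite quotient of $Z(P)$, so its composition factors occur in $D$. The module $\Pi_2(P)$ is finitely generated and free over $\Z_p$, and its reduction mod $p$ embeds in $D$. Long exact sequences and Nakayama's lemma give $\Lambda^*(\Gamma;\Pi_n(P))=0$ for all $n\ge1$.

Filtering by conjugacy classes and using Recollection~\ref{r:decomp}(3), we may therefore replace $\Pi_n$ by its quotient supported on the subgroups that contain $T$. These subgroups are closed under passing to overgroups, so the higher limits can be computed on the full subcategory that they span. By Lemma~\ref{overT}(2), this subcategory is equivalent to the $p$-orbit category of $W$. By Lemma~\ref{overT}(1), $\Pi_n$ restricts to the Mackey functor $H^{2-n}(-;L)$ on it. So the higher limits vanish.
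\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
By Theorem~\ref{fusion}, $\cF=\cF'$. The restrictions of $j'$ therefore form an element of $\lim_\bO[BP,BX']$. By Recollection~\ref{r:decomp}, and Theorem~\ref{vanish} for $X'$, this element comes from a map $f\colon BX\to BX'$ that is unique up to homotopy. In other words, there is a unique homotopy class $f$ with $fj|_{BS}\simeq j'|_{BS}$. The same holds for the pairs $(X',X)$, $(X,X)$ and $(X',X')$, so $f$ is an equivalence.

By Lemma~\ref{overT}(1), $fj\simeq j'$. Thus exactly one component of $\map(BX,BX')$ maps to $\map(BN,BX')_{j'}$, and by Lemma~\ref{overT}(3) it does so by an equivalence. The homotopy fiber over $j'$ is therefore contractible. This completes the induction, and with it the proof of Theorem~\ref{main}.
\end{proof}

\begin{rem}
Proposition~\ref{norm} fails without the hypothesis on coroots. In $\SO(3)$ at $p=2$, take $P$ to be the diagonal four-group and $R$ dihedral of order eight. Then $(*)$ holds, but $\nu_{R/P}$ is non-zero on $D=P$.
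\end{rem}

\section{Appendix: Results used from the literature}\label{s:app}

\subsection{Centralizers, quotients and roots}

\begin{recol}[Tori and centralizers]\label{r:tori}
Let $X$ be a connected $p$-compact group, and let $G$ be any $p$-compact group.
\begin{enumerate}
\item $W$ acts faithfully on $L$ and is the group of automorphisms of $T$ that preserve $i$ up to homotopy. We have $\map(BT,BX)_i\simeq BT\pcom$. The centralizer of a maximal torus of $G$ has that torus as its identity component. Each homomorphism $\Z/p\to X$ is conjugate into $T$ \cite[\S\S5, 8, 9]{DW94}. Elements of $T$ that are conjugate in $X$ are conjugate under $W$ \cite[Prop.~3.4]{DW95b}.
\item For $A\le T$, the $p$-compact group $C_X(A)$ has maximal torus normalizer $C_N(A)$. The Weyl group of $C_X(A)_1$ is generated by the reflections $\sigma$ with $\beta_\sigma(A)=0$ \cite[Thm.~7.6]{DW95a}; see \cite{AG08} for the translation into roots. The group $C_X(A)$ is connected if $A$ is divisible \cite{MN}, and it has smaller dimension than $X$ unless $A$ is central \cite{DW94,DW95a}.
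\item $Z$ is the discrete center of $X$, the quotient $X/Z$ is center-free, and $BZ\to\map(BX,BX)_1$ is a $p$-completion \cite{DW95a}.
\item A monomorphism of maximal rank between connected $p$-compact groups is an isomorphism if it induces an isomorphism of Weyl groups \cite[\S4]{DW95a}.
\item If $G_1$ is not a torus, then every homomorphism $\Z/p\to G$ has infinite centralizer. This is the theorem of Dwyer--M{\o}ller \cite{DM}, applied to the conjugation action on $G_1$.
\end{enumerate}
\end{recol}

\begin{recol}[Central quotients]\label{r:quot}
Let $A$ be a central discrete $p$-toral subgroup of a $p$-compact group $G$. There is a principal fibration $BA\pcom\to BG\to B(G/A)$, with $G/A$ a $p$-compact group \cite[\S8]{DW94}. A connected $p$-compact group is such a quotient of each of its connected finite covers \cite{MN}.
\begin{enumerate}
\item Maximal torus normalizers of $G/A$ pull back to maximal torus normalizers of $G$ \cite[Thm.~1.2]{Mo99}. If $G$ is connected, the center of $G/A$ is $Z(G)/A$ \cite{MN}.
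\item For each $p$-compact group $Y$, the map $\map(B(G/A),BY)\to\map(BG,BY)$ is an equivalence onto the components of maps that are null on $BA$ \cite[Prop.~3.5]{Dw}, \cite[Prop.~10.1]{DW95a}.
\item For $z\colon\Z/p\to G$ we have $\dim C_G(z)=\dim A+\dim C_{G/A}(z)$. This follows by applying $\map(B\Z/p,-)$ to the fibration.
\end{enumerate}
These statements also apply to the completions of discrete $p$-toral groups. For such groups $P$ and $Q$, we have $[BP\pcom,BQ\pcom]=\Hom(P,Q)/\Inn(Q)$ \cite[\S3]{DW95a}.
\end{recol}

\begin{recol}[Root subgroups {\cite{DW05,AG08}}]\label{r:root}
Let $X$ be connected. For $p$ odd, $\Z_pb_\sigma=(1-\sigma)L$. For $p=2$, let $T^\pm(\sigma)$ be the maximal divisible subgroup of $T$ on which $\sigma$ acts as $\pm1$. The connected group $X(\sigma)=C_X(T^+(\sigma))$ has Weyl group $\langle\sigma\rangle$ and center $\ker\beta_\sigma$. The root subgroup $N_\sigma$ consists of the elements of $C_N(T^+(\sigma))$ that are conjugate in $X(\sigma)$ to an element of $T^-(\sigma)$. It is an extension of $\langle\sigma\rangle$ by $T^-(\sigma)$. The module $\Z_2b_\sigma$ is $(1-\sigma)L$ if this extension splits, and $\ker(1+\sigma)$ if it does not.
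\end{recol}

\begin{lemma}\label{roots}
Let $X$ be connected.
\begin{enumerate}
\item If $G\to X$ is a connected subgroup of maximal rank, then each reflection of $G$ has the same coroot in $G$ as in $X$, and for $p=2$ the same root subgroup.
\item If $A\le Z$, then up to units the roots of $X$ are the composites of the roots of $X/A$ with $T\to T/A$.
\end{enumerate}
\end{lemma}

\begin{proof}
A root is determined up to a unit by its kernel in $T$. For $p$ odd both claims are clear, since $\sigma$ has order prime to $p$ and so $(T/A)^\sigma=T^\sigma/A$. For $p=2$, the maps $G(\sigma)\to X(\sigma)$ and $X(\sigma)/A\to(X/A)(\sigma)$ are isomorphisms by Recollection~\ref{r:tori}(4). The first gives (1), and the second gives (2) on passing to centers.
\end{proof}

\subsection{Fusion systems and higher limits}

\begin{recol}[The fusion system {\cite[\S\S2, 3, 10]{BLO}}]\label{r:fusion}
A \emph{Sylow subgroup} of a $p$-compact group is a maximal discrete $p$-toral subgroup, such as $S$ in $X$. Its maximal divisible subgroup is a maximal torus. The category $\cF$ has the subgroups of $S$ as objects, and as morphisms the homomorphisms $\phi$ with $j\circ B\phi\simeq j$. It is a saturated fusion system, and the groups $\Out_\cF(P)$ are finite. We use the following properties.
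\begin{enumerate}
\item A subgroup $E$ is fully centralized if and only if $C_S(E)$ is a Sylow subgroup of $C_X(E)$. An $\cF$-isomorphism from $E'$ onto such an $E$ extends over $E'C_S(E')$ (the extension axiom).
\item For each $P$, some morphism $N_S(P)\to S$ carries $P$ to a fully normalized subgroup $P'$. Such a $P'$ is fully centralized, and $\Out_S(P')$ is a Sylow $p$-subgroup of $\Out_\cF(P')$.
\item Call $P$ \emph{centric} if $C_S(P')\le P'$ for all $P'$ isomorphic to $P$ in $\cF$, and \emph{radical} if $\Out_\cF(P)$ has no non-trivial normal $p$-subgroup. Every morphism is a composite of restrictions of automorphisms of centric radical subgroups (Alperin's fusion theorem).
\end{enumerate}
\end{recol}

\begin{recol}[Higher limits for finite groups]\label{r:lim}
Let $\Gamma$ be a finite group and $V$ a $\Z_{(p)}[\Gamma]$-module. The groups $\Lambda^*(\Gamma;V)$ are the derived limits, over the $p$-orbit category of $\Gamma$, of the contravariant functor with value $V$ at the trivial subgroup and $0$ elsewhere. A $p$-local functor $F$ concentrated on the conjugacy class of $Q$ has derived limits $\Lambda^*(N_\Gamma(Q)/Q;F(Q))$ \cite[\S5]{JMO}. The contravariant part of a $p$-local Mackey functor has $\lim^m=0$ for $m>0$ \cite[Prop.~5.14]{JM}, \cite[Prop.~5.2]{JMO}.
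\end{recol}

\begin{recol}[The subgroup decomposition {\cite[\S\S3--6, 10]{BLO}}]\label{r:decomp}
The centric subgroups with $P=P^\bullet$, in the notation of \cite{BLO}, form finitely many $\cF$-conjugacy classes and include all subgroups that contain $T$. Let $\bO$ be the category with these objects and with morphism sets $\Inn(Q)\backslash\Hom_\cF(P,Q)$.
\begin{enumerate}
\item The homotopy functor $P\mapsto BP$ lifts to a functor $\tilde B$ from $\bO$ to spaces, with a mod $p$ equivalence $\hocolim\tilde B\to BX$ that restricts to $j$ on each $BP$.
\item $\map(BP,BX)_j\simeq BZ(P)\pcom$, naturally in $P$.
\item A $p$-local contravariant functor $F$ on $\bO$ concentrated on the class of $P$ has derived limits $\Lambda^*(\Out_\cF(P);F(P))$.
\end{enumerate}
Given $(f_P)\in\lim_\bO[BP,Y]$ with each $\map(BP,Y)_{f_P}$ a simple space, the obstructions to realizing it by a map $\hocolim\tilde B\to Y$ lie in $\lim^{n+1}\pi_n(\map(BP,Y)_{f_P})$, $n\ge1$. The obstructions to uniqueness lie in the corresponding groups $\lim^n$ \cite{Wo}.
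\end{recol}

\subsection{Examples and normalizers}
The remaining results are used only in Section~\ref{s:red}.

\begin{recol}[The examples]\label{r:exist}
Every finite $\Z_p$-reflection group is a product of a group $(W_1,L_1\otimes\Z_p)$, with $(W_1,L_1)$ a $\Z$-reflection group, and of \emph{exotic} groups, that is, irreducible groups with non-rational character. An exotic group is determined by its $\Q_p$-representation \cite[Thm.~11.1]{AGMV}. Each exotic group is the Weyl group of a connected $p$-compact group \cite{CE,Ag,No,DW93}, and it supports only one root datum. For $p=2$ there is a single exotic group. It is realized by the simply connected $2$-compact group $\DI(4)$, whose coroots are primitive \cite{DW93}, \cite[Rem.~7.2]{DW05}.
\end{recol}

\begin{recol}[Normalizers and root data]\label{r:norm}
Let $X$ and $X'$ be connected. Call an isomorphism $N\to N'$ \emph{admissible} if $p$ is odd, or if $p=2$ and it carries root subgroups to root subgroups.
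\begin{enumerate}
\item Each isomorphism $\D_X\to\D_{X'}$ extends to an admissible isomorphism $N\to N'$, unique up to conjugation by $T'$. For $p$ odd this holds because $N$ splits and $H^1(W;T)=0$ \cite{An}. For $p=2$ see \cite{DW05,AG08}.
\item Each equivalence $f\colon BX\to BX'$ satisfies $fj\simeq j'\circ B\alpha$ for an admissible $\alpha$ \cite{AG08}.
\item There is a map $B\Aut(BX)\to(B^2\cZ(\D_X))_{h\Out(\D_X)}$ that induces $\Phi$ on $\pi_1$ and an isomorphism on $\pi_n$ for $n\ge2$ \cite[Thm.~A and \S5]{AG08}.
\item The map $L\to\pi_1X$ is onto, and its kernel is that of $H_2(BT)\to H_2(BN)$, where $H_2=\lim_nH_2(-;\Z/p^n)$ \cite[Thm.~1.1]{DW09}.
\end{enumerate}
\end{recol}

\end{document}
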